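\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\cont}[1]{\stackrel{#1}{\frown}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\G}{\mathsf{G}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\inv}{inv}

\begin{document}

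\title[$q$-Gaussian factors on two generators]{Infinitely many $q$-Gaussian factors on two generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the von Neumann algebra generated by two $q$-Gaussian variables is not a free group factor when $q$ is close to $1$, and that it runs through infinitely many isomorphism classes as $q\to1$. The same holds for every finite number $d\geq2$ of generators, with thresholds independent of $d$. The proof rests on a new estimate for the contractions of kernels that are Lie polynomials. It makes the Malliavin matrix of the associated multiple integrals almost scalar, which gives a spectral gap on the space of bi-integrals.
\end{abstract}
\maketitle

\section{Introduction}

Let $-1<q<1$, let $x_1,\dots,x_d$ be a standard family of $q$-Gaussian variables in the sense of Bo\.zejko and Speicher \cite{BS91,BKS97}, and let $M_q(d)$ be the von Neumann algebra it generates. For $q=0$ the family is semicircular and $M_0(d)$ is the free group factor $L(\mathbb F_d)$. Guionnet and Shlyakhtenko proved in \cite{GS14} that for each finite $d\geq 2$,
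\begin{equation}\label{GS}
M_q(d)\cong L(\mathbb F_d)
\end{equation}
as soon as $|q|$ is small enough in terms of $d$. For $d=\infty$, Caspers \cite{Cas23} showed that \eqref{GS} fails whenever $q\neq0$, and Ding and Yang \cite{DY26} showed that $M_q(\infty)$ determines $q$. Whether \eqref{GS} persists for a given finite $d$ and all $q$ is the finite-dimensional isomorphism problem, recorded as open for instance in \cite{AJW26}. We answer it in the negative for every $d\geq2$ (Theorem \ref{isothm} contains the full statement).

\begin{theorem*}
There is a number $q_*<1$ such that, for all $q\in(q_*,1)$ and all integers $d\geq2$, the factor $M_q(d)$ is not isomorphic to an interpolated free group factor.
\end{theorem*}

No large number of generators is needed: the theorem applies to $d=2$. Moreover, the isomorphism class keeps changing as $q$ approaches $1$.

\begin{theorem*}
For each fixed integer $d\geq2$, the factors $M_q(d)$, $0<q<1$, fall into infinitely many classes up to stable isomorphism.
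\end{theorem*}

One step of our proof parallels the method of Bourguin and Campese \cite{BC18}, which extends that of \cite{KNPS12}. To quantify the free Fourth Moment Theorem, they multiply the gradients of a multiple integral by means of a product formula, sort the result by the order of the contractions, and conclude that it is almost constant when the non-trivial contractions are small. We make a similar computation for the whole Malliavin matrix of a family of about $2^k/k$ integrals of order $k\approx\log(1/(1-q))$ in $x_1,x_2$, whose kernels are Lie polynomials. Their non-trivial contractions are at most of order $1-q$, up to powers of $k$ (Proposition \ref{contractions}). An integration by parts turns this into a spectral gap for their action on bi-integrals (Proposition \ref{gap}). Yet the same integrals almost commute with every element of moderate degree, and in the limit $q\to1$ these elements form an algebra normalized by a group with trivial commutant (Proposition \ref{ergodic}). Together, these facts exclude the deformation that every free group factor possesses (Theorem \ref{main}).

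Several ideas are borrowed. The last step adapts Popa's malleability and spectral gap arguments \cite{Pop07,Pop08}. The random graphs of Section \ref{seccont} are a Fock space form of Speicher's random signs \cite{Spe92}. Proposition \ref{ergodic} uses Mourre's positive commutator method \cite{Mou81}, and the flows in it were suggested by the growth of operator size in the double-scaled SYK model \cite{LS23}. The bimodule estimates of Proposition \ref{examples} go back to Shlyakhtenko \cite{Shl04} and Avsec \cite{Avs11}.

Earlier work had shown that, for $2\leq d<\infty$ and all $q$, the algebras $M_q(d)$ share many properties of free group factors. They are non-injective \cite{Nou04}, they are factors \cite{Ric05}, they are strongly solid \cite{Avs11}, and their generators have Lipschitz conjugate variables \cite{MS23}. The first non-isomorphism result for $d=\infty$ concerned the $C^*$-algebras \cite{BCKW23}. Our results contrast with the recently announced isomorphism of all free group factors \cite{Ope26}, which we do not use.

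Section \ref{prelim} collects the facts we need on $q$-Gaussian calculus and bimodules. Section \ref{results} contains the contraction estimates, the spectral gap and the obstruction to malleability. Section \ref{application} applies this obstruction to the isomorphism problem.

\section{Preliminaries}\label{prelim}

\subsection{Elements of $q$-Gaussian calculus}
The material of this subsection can be found in \cite{BS91,BS94,BKS97}. Let $H$ be a finite-dimensional real Hilbert space. We write $\F_n=\F_n(H)$ for $H_\C^{\otimes n}$ with the inner product, linear in the first variable,
\[
\ip{h_1\otimes\dots\otimes h_n,\,g_1\otimes\dots\otimes g_n}=\sum_{\sigma\in\mathfrak S_n}q^{\inv\sigma}\prod_{t}\ip{h_t,g_{\sigma(t)}},
\]
where $\inv\sigma$ is the number of inversions. This is a sum over matchings of letters in which each crossing has weight $q$. By \cite{BS94}, the form remains positive semidefinite if a crossing of the basis letters $e_i,e_j$ has weight $q_{ij}=q_{ji}\in[-1,1]$ instead.

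On $\F(H)=\bigoplus_{n\geq0}\F_n$, with vacuum $\Omega$, let $N$ be the number operator, and set $\ell(f)g=f\otimes g$ and $r(f)g=g\otimes f$. For $g,h\in H$,
\begin{equation}\label{ccr}
\ell(g)^*\ell(h)=\ip{g,h}+q\,\ell(h)\ell(g)^*,\qquad \ell(g)^*r(h)=\ip{g,h}q^N+r(h)\ell(g)^*,
\end{equation}
and the same holds with $\ell$ and $r$ exchanged.

Put $\lambda=1-q$ and $[n]=(1-q^n)/\lambda$. For $q\geq0$, in the group $C^*$-algebra of $\mathfrak S_n$,
\begin{equation}\label{Pn}
0\leq\sum_{\sigma}q^{\inv\sigma}\sigma\ \leq\ [n]\sum_{\sigma(1)=1}q^{\inv\sigma}\sigma .
\end{equation}
Indeed, both sums are positive, the first is the product of the second with an element of norm at most $[n]$, and the square root is operator monotone. Hence, for orthonormal vectors $e_i\in H$,
\begin{equation}\label{row}
\sum_i\ell(e_i)\ell(e_i)^*\leq[N]\leq\lambda^{-1},\qquad\sum_ir(e_i)r(e_i)^*\leq[N].
\end{equation}

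The algebra $M=M_q(H)$ is generated by the operators $x(h)=\ell(h)+\ell(h)^*$, $h\in H$, and $M_q(d)=M_q(\R^d)$. The vacuum state $\varphi$ is a faithful trace, and we identify $L^2(M)$ with $\F(H)$. Right multiplication by $x(h)$ is then $r(h)+r(h)^*$. The multiple integral (or Wick product) of a kernel $f\in\F_n$ is the polynomial $I(f)\in M$ with $I(f)\Omega=f$. Its adjoint is $I(f^*)$, where $f^*$ is obtained by reversing and conjugating the letters.

We reserve $\otimes$ for the concatenation of kernels and write $\boxtimes$ for the Hilbert space tensor product. The adjoint of concatenation is the map $\Delta_{a,b}\colon\F_{a+b}\to\F_a\boxtimes\F_b$ given by
\begin{equation}\label{coproduct}
\Delta_{a,b}(h_1\otimes\dots\otimes h_{a+b})=\sum_{|S|=a}q^{\iota(S)}h_S\boxtimes h_{S^c},
\end{equation}
where $h_S$ is the subword indexed by $S$ and $\iota(S)=\#\{t<t':t\notin S,\ t'\in S\}$.

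\begin{definition}
Let $f\in\F_k$, $g\in\F_n$ and $0\leq j\leq k\wedge n$. Write $\Delta_{k-j,j}f=\sum f_{(1)}\boxtimes f_{(2)}$ and $\Delta_{j,n-j}g=\sum g_{(1)}\boxtimes g_{(2)}$. The $j$-th contraction of $f$ and $g$ is
\[
f\cont jg=\sum\ell(f_{(1)})\ell(f_{(2)}^*)^*g=\sum\ip{g_{(1)},f_{(2)}^*}\,f_{(1)}\otimes g_{(2)}.
\]
\end{definition}
With this notation, the Wick formula of \cite{BKS97} is the product formula
\begin{equation}\label{product}
I(f)I(g)=\sum_{j=0}^{k\wedge n}I(f\cont jg).
\end{equation}

\subsection{Gradient operator, bi-integrals and deformations}
Let $H'$ be a copy of $H$, whose vectors we call primed. Let $\widetilde M=M_q(H\oplus H')$ and let $E\colon\widetilde M\to M$ be the conditional expectation. The rotations $h\mapsto h\cos\theta+h'\sin\theta$, $h'\mapsto-h\sin\theta+h'\cos\theta$, applied to every letter of a kernel, define trace-preserving automorphisms $\alpha_\theta$ of $\widetilde M$. Let $\K$ be the space of polynomials whose kernels have exactly one primed letter. For a polynomial $F\in M$ and for $V\in\K$, the gradient and the divergence are
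\[
\nabla F=\frac{d}{d\theta}\Big|_{0}\alpha_\theta(F)\in\K,\qquad\delta V=-\frac{d}{d\theta}\Big|_0E\alpha_\theta(V).
\]
On kernels, $\nabla$ primes one letter in all possible ways and $\delta$ erases the prime. They are adjoint to each other, and $\delta\nabla=N$. The Leibniz rule gives
\begin{equation}\label{ibp}
\delta(VG)=(\delta V)G-E(V\nabla G)
\end{equation}
for polynomials $G\in M$. Set $\Gamma(F,G)=E(\nabla F\,\nabla G)$. Differentiating $E\alpha_\theta(FG)$ twice gives $2\Gamma(F,G)=(NF)G+F(NG)-N(FG)$, so that by \eqref{product},
\begin{equation}\label{gamma}
\Gamma(I(f),I(g))=\sum_{j\geq1}j\,I(f\cont jg).
\end{equation}
This expansion plays the role of the one obtained in \cite{BC18} from the biproduct formula. Since $E\alpha_\theta=(\cos\theta)^N$ on $L^2(M)$, we also have
\begin{equation}\label{lip}
\Vert N^{1/2}a\Vert_2=\sup_{\theta\neq0}|\theta|^{-1}\norm{\alpha_\theta(a)-a}_2,\qquad a\in M.
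\end{equation}

We refer to \cite{AP} for bimodules, their tensor products $\otimes_M$, and ultraproducts. The bi-integrals $I(f)\boxtimes I(g)$ span a dense subspace of $L^2(M)\boxtimes L^2(M)$, on which $M$ acts by $a(F\boxtimes G)b=aF\boxtimes Gb$. This is the action $\sharp$ of \cite{BC18}. For any tracial $M$, we call an $M$-$M$-bimodule \emph{coarse} if it embeds in a multiple of $L^2(M)\boxtimes L^2(M)$. A vector $\zeta$ of a bimodule is \emph{subtracial} if $\norm{a\zeta}\leq\norm a_2$ and $\norm{\zeta a}\leq\norm a_2$ for all $a\in M$. In that case,
\begin{equation}\label{four}
\norm{a\zeta b}^2=\ip{a^*a\zeta,\zeta bb^*}\leq\norm{a^*a}_2\norm{bb^*}_2 .
\end{equation}
The following is a variant of Popa's notion of s-malleability \cite{Pop08}.

\begin{definition}\label{defmall}
Let $p\geq1$ be an integer. A $\mathrm{II}_1$ factor $M$ is \emph{$p$-malleable} if there are a tracial von Neumann algebra $\A\supset M$ and trace-preserving automorphisms $\beta,\gamma_0,\gamma_1,\dots$ of $\A$ such that:
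\begin{enumerate}[(i)]
\item $\beta$ is the identity on $M$, and $\gamma_j=\beta\gamma_{j+1}^{-1}\beta^{-1}\gamma_{j+1}$ modulo inner automorphisms;
\item $\norm{\gamma_j(a)-a}_2\to0$ for every $a\in M$;
\item $L^2(\A)$, with the actions $a\cdot z\cdot b=az\gamma_0(b)$ of $M$, is coarse;
\item the $p$-th tensor power over $M$ of $L^2(\A)\ominus L^2(M)$ is coarse.
\end{enumerate}
\end{definition}

\section{Main results}\label{results}

Throughout this section, $\lambda=1-q$ is smaller than a suitable absolute constant, and $C$ denotes absolute constants. In particular, nothing depends on $\dim H$.

\subsection{Connected kernels and their contractions}\label{seccont}
Let $\G$ be the random graph on $\{1,\dots,n\}$ whose edges are present independently with probability $\lambda/2$. Put $\epsilon_{uv}=-1$ if $uv$ is an edge and $\epsilon_{uv}=1$ otherwise, so that $\E\epsilon_{uv}=q$. For $f=h_1\otimes\dots\otimes h_n$, define
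\[
\hat f(\G)=\frac1{\sqrt{n!}}\sum_{\sigma\in\mathfrak S_n}\epsilon_\G(\sigma)\,h_{\sigma(1)}\boxtimes\dots\boxtimes h_{\sigma(n)},\qquad\epsilon_\G(\sigma)=\prod_{u<v,\ \sigma(u)>\sigma(v)}\epsilon_{uv},
\]
and extend by linearity. We record four properties.

First, $\E[\epsilon_\G(\sigma)\epsilon_\G(\pi)]=q^{\inv(\sigma\pi^{-1})}$, so $\E|\hat f|^2=\norm f^2$. Second, exchanging the vertices $u$ and $u+1$ exchanges the corresponding tensor legs of $\hat f$ and multiplies it by $\epsilon_{u,u+1}$. Thus $|\hat f(\G)|$ is invariant under relabelling. Third, $\widehat{f^*}=(-1)^{e(\G)}\overline{\hat f}$, where $e(\G)$ is the number of edges.

For the fourth, let $n=a+b$. Let $\G_1$ and $\G_2$ be the graphs induced on the first $a$ and the last $b$ vertices, and let $c$ be the number of edges between them. Regard elements of $\F_a\boxtimes\F_b$ as functions of $(\G_1,\G_2)$. Averaging over the edges between the two parts and comparing with \eqref{coproduct} gives
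\begin{equation}\label{condexp}
\Delta_{a,b}f=\binom na^{1/2}\E[\hat f\mid\G_1,\G_2],\qquad
\Delta^{\mathrm{op}}_{a,b}f=\binom na^{1/2}\E[(-1)^c\hat f\mid\G_1,\G_2],
\end{equation}
where $\Delta^{\mathrm{op}}_{a,b}$ is $\Delta_{b,a}$ followed by the exchange of the two factors.

\begin{definition}
A kernel $f\in\F_n$, $n\geq 1$, is \emph{connected} if $\hat f$ vanishes on every disconnected graph.
\end{definition}

Define real subspaces by $\mathscr L_1(H)=H$ and $\mathscr L_{n+1}(H)=\operatorname{span}_\R\{h\otimes f-f\otimes h:h\in H,\ f\in\mathscr L_n(H)\}$. These are the homogeneous components of the free Lie algebra on $H$.

\begin{lemma}\label{lie}
Every $f\in\mathscr L_n(H)$ is connected and satisfies $f^*=(-1)^{n-1}f$.
\end{lemma}
\begin{proof}
Both claims follow by induction, the second one at once. For the first, let $g=h\otimes f-f\otimes h\in\F_n$. Then $\sqrt n\,\hat g(\G)$ is the sum over the vertices $v$ of $\hat f(\G-v)$, with $h$ inserted at $v$, multiplied by $\prod_{u<v}\epsilon_{uv}-\prod_{u>v}\epsilon_{uv}$. If $f$ is connected, a non-zero term requires that $\G-v$ be connected and that $v$ have a neighbour.
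\end{proof}

Let $\kappa_1$ and $\kappa_2$ be the numbers of connected components of $\G_1$ and $\G_2$. The operator $\Delta_{a,b}$ can have norm exponential in $n$, but suitable weights remove this growth.

\begin{lemma}\label{cuts}
Let $f\in\F_n$, where $n=a+b\leq m$, $m\geq1$ and $\lambda m^5\leq1$. Then:
\begin{enumerate}[(i)]
\item $\Vert m^{-\kappa_1/2}\Delta_{a,b}f\Vert\leq C\norm f$;
\item $\Vert m^{-\kappa_1/2}(\Delta_{a,b}-\Delta_{a,b}^{\mathrm{op}})f\Vert\leq C(\lambda m^3)^{1/2}\norm f$;
\item $\Vert m^{(\kappa_1+\kappa_2)/2}\Delta_{a,b}f\Vert\leq C(\lambda m^5)^{1/2}\norm f$ if $f$ is connected and $a,b\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a set $S$ of vertices, let $c(S),\kappa_1(S),\kappa_2(S)$ be defined from the partition $(S,S^c)$. Let $\chi$ be a real function of $c$, let $\omega\geq0$ be a function of $(\kappa_1,\kappa_2)$, and let $0<z\leq1$. As $c$ is independent of $(\G_1,\G_2)$, the Cauchy--Schwarz inequality and invariance under relabelling give
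\begin{equation}\label{cs}
\binom na\E\Big[\omega\,\big|\E[\chi\hat f\mid\G_1,\G_2]\big|^2\Big]\leq\E[\chi^2z^{-c}]\ \E\Big[|\hat f|^2\sum_{|S|=a}\omega(S)z^{c(S)}\Big].
\end{equation}
Moreover, $c$ is binomial with parameters $ab$ and $\lambda/2$, so
\[
\E[z^{-c}]\leq e^{\lambda m^2/z},\qquad\E[z^{-c}\mathbf 1_{c\geq1}]\leq e^{\lambda m^2/z}-1 .
\]
Fix a spanning tree and a root in each component of $\G$. The tree edges and the roots number $n$ in total. A set $S$ is determined by the set $T$ of tree edges that it cuts and the set of roots that it contains. These two sets have at most $c(S)$ and $\kappa_1(S)$ elements, respectively.

For (i) and (ii), take $z=1/m$ and $\omega=m^{-\kappa_1}$. The sum over $S$ in \eqref{cs} is at most $(1+1/m)^n\leq e$. In view of \eqref{condexp}, the choices $\chi=1$ and $\chi=1-(-1)^c$ give the two claims.

For (iii), take $\chi=1$, $z=\lambda m^2$ and $\omega=m^{\kappa_1+\kappa_2}$. Only connected graphs contribute. For these, $T\neq\emptyset$ and $\kappa_1(S)+\kappa_2(S)\leq|T|+1$. The sum over $S$ is therefore at most $2m((1+zm)^m-1)\leq4\lambda m^5$.
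\end{proof}

\begin{proposition}\label{contractions}
Let $f\in\F_k$ be connected and let $g\in\F_n$, both of norm one, where $k+n\leq m$ and $\lambda m^5\leq1$.
\begin{enumerate}[(i)]
\item Concatenation has norm at most $Cm^{1/2}$ on $\{\text{connected kernels of order }k\}\boxtimes\F_n$.
\item For $0<j<k$ and $j\leq n$, one has $\Vert f\cont jg\Vert\leq C(\lambda m^5)^{1/2}$. If in addition $g$ is connected and $j<n$, then $\Vert f\cont jg\Vert\leq C\lambda m^5$.
\item If $X=I(f)$ and $G$ is any polynomial of degree at most $m-k$, then
\[
\norm{XG}_2+\norm{GX}_2\leq Cm\norm G_2,\qquad\norm{XG-GX}_2\leq C\lambda^{1/2}m^4\norm G_2 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
An element of the space in (i) is supported on $\{\kappa_1=1\}$. Pairing it with $\Delta_{k,n}h$, for $h\in\F_{k+n}$, and using Lemma \ref{cuts}(i) proves (i). In the same way, Lemma \ref{cuts}(ii) gives
\begin{equation}\label{leftright}
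\norm{f\otimes g-g\otimes f}\leq C\lambda^{1/2}m^2 .
\end{equation}

For (ii), choose an orthonormal basis of $H$. Kernels then become scalar functions of graphs whose vertices are marked by basis vectors, with counting measure on the marks. For $h\in\F_{k+n-2j}$,
\[
\ip{f\cont jg,h}=\iiint(-1)^{e(y)}\,\Delta f(x,y)\,\Delta g(y,z)\,\overline{\Delta h(x,z)}\,dx\,dy\,dz,
\]
where $x,y,z$ are marked graphs on $k-j$, $j$ and $n-j$ vertices. Such an integral is bounded by the product of the three $L^2$ norms. After inserting weights whose product is one, we obtain
\[
|\ip{f\cont jg,h}|\leq\Vert m^{(\kappa_1+\kappa_2)/2}\Delta f\Vert\ \Vert m^{-\kappa_1/2}\Delta g\Vert\ \Vert m^{-\kappa_1/2}\Delta h\Vert .
\]
Apply Lemma \ref{cuts}(iii) to $f$ and Lemma \ref{cuts}(i) to $g$ and $h$. For the second claim, apply Lemma \ref{cuts}(iii) to $g$ instead.

For (iii), expand both products by \eqref{product}. For fixed $j$, different homogeneous components of $G$ give orthogonal terms. The kernel $f^*$ is connected and $g\cont jf=(f^*\cont jg^*)^*$, so (ii) covers all terms with $0<j<k$. The terms with $j=0$ are $\ell(f)G$ and $r(f)G$. They are bounded by (i), and their difference by \eqref{leftright}. The terms with $j=k$ are $\ell(f^*)^*G$ and $r(f^*)^*G$, and they obey the same bounds by duality.
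\end{proof}

\subsection{A bound for the divergence}
The next estimate is uniform in the degree of the polynomials $G_\mu$. This matters because it will be applied to bi-integrals of arbitrary order.

\begin{proposition}\label{divergence}
Let $V_\mu\in\K$ be finitely many elements of degree at most $k$, and let $G_\mu\in M$ be polynomials. Then $W=\sum_\mu V_\mu G_\mu$ satisfies $\norm{\delta W}_2\leq k\lambda^{-1/2}\norm W_2$.
\end{proposition}
\begin{proof}
Suppose that two kernels $\xi_1,\xi_2$ are annihilated by $r(h)^*$ for all $h$ in a real subspace $K$. Then $r(h)^*(\xi_i\otimes g)=\xi_i\otimes r(h)^*g$ for $h\in K$. By induction on the degree, for kernels $g_1,g_2$ over $K$,
\begin{equation}\label{primary}
I(\xi_1)I(g_1)=I(\xi_1\otimes g_1),\qquad\ip{\xi_1\otimes g_1,\xi_2\otimes g_2}=\ip{\xi_1,\xi_2}\ip{g_1,g_2}.
\end{equation}
Let $\K_n$ be the component of order $n$ of $\K$, and let $\K_n^0\subset\K_n$ be the common kernel of the $r(h)^*$, $h\in H$. Then $\K_n=\K_n^0\oplus(\K_{n-1}\otimes H_\C)$. Iterating this and using \eqref{primary}, we can write
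\[
W=\sum_i\xi_i\otimes g_i,\qquad\norm W_2^2=\sum_i\norm{g_i}^2,
\]
where the $\xi_i$ form a homogeneous orthonormal basis of $\bigoplus_{n\leq k}\K_n^0$ and the $g_i$ are finite sums of kernels over $H$.

We claim that for arbitrary finite sums $\tilde g_i$ of kernels over $H\oplus H'$, the vector $\Theta=\sum_i\xi_i\otimes\tilde g_i$ satisfies
\begin{equation}\label{creation}
\norm\Theta^2\leq\lambda^{-1}\sum_i\norm{\tilde g_i}^2 .
\end{equation}
By orthogonality, we may assume that each $\tilde g_i$ has exactly $n-1$ primed letters. A matching that contributes to $\ip{\Theta,\Theta}$ induces a permutation $\sigma\in\mathfrak S_n$ of the primed letters. Hence $\norm\Theta^2=\sum_\sigma q^{\inv\sigma}\psi(\sigma)$, where $\psi(\sigma)$ is the sum over the matchings inducing $\sigma$, with weight one for each crossing of two primed letters.

The function $\psi$ is positive definite. To see this, take $n$ orthogonal copies of $H'$, and let $\Theta_\sigma$ be obtained from $\Theta$ by moving its $t$-th primed letter to copy number $\sigma(t)$. Use the mixed form in which two letters from these copies cross with weight $1$ and all other crossings have weight $q$. It is positive semidefinite, and the product of $\Theta_\sigma$ and $\Theta_\pi$ is $\psi(\pi^{-1}\sigma)$.

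It now follows from \eqref{Pn} that $\norm\Theta^2\leq[n]\sum_{\sigma(1)=1}q^{\inv\sigma}\psi(\sigma)$. The last sum is the squared norm, in the usual $q$-Fock space, of the vector obtained from $\Theta$ by moving the primed letter of each $\xi_i$ to a third copy of $H$. By \eqref{primary} with $K=H\oplus H'$, it equals $\sum_i\norm{\tilde g_i}^2$. This proves \eqref{creation}.

Finally, $\Phi(\theta)=\sum_i\alpha_\theta(\xi_i)\otimes g_i$ is a trigonometric polynomial of degree at most $k$, and by \eqref{creation},
\[
\norm{\Phi(\theta)}=\Big\Vert\sum_i\xi_i\otimes\alpha_{-\theta}(g_i)\Big\Vert\leq\lambda^{-1/2}\norm W_2 .
\]
Bernstein's inequality gives $\norm{\Phi'(0)}\leq k\lambda^{-1/2}\norm W_2$, and $E\Phi'(0)=-\delta W$.
\end{proof}

\subsection{A spectral gap on bi-integrals}
From now on $\dim H\geq2$, and we fix orthonormal vectors $e_1,e_2\in H$. Let $k$ be an odd prime with $4\log_2(1/\lambda)\leq k\leq8\log_2(1/\lambda)$. By Witt's formula \cite{Reu93}, the space $\mathscr L_k(\R e_1\oplus\R e_2)$ has dimension $D=(2^k-2)/k\geq\lambda^{-2}$. Let $f_1,\dots,f_D$ be an orthonormal basis of it, and set
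\[
X_\mu=I(f_\mu),\qquad V_\mu=\nabla X_\mu,\qquad\Gamma_{\mu\nu}=\Gamma(X_\mu,X_\nu),\qquad U=\Av_\mu[X_\mu,V_\mu],
\]
where $\Av$ is the average over $\{1,\dots,D\}$. By Lemma \ref{lie}, $X_\mu$ and $V_\mu$ are self-adjoint. We write $A\lesssim B$ for $A\leq Ck^CB$.

\begin{lemma}\label{malliavin}
One has $\norm{\Gamma_{\mu\nu}-k\mathbf 1_{\mu=\nu}}_2\lesssim\lambda$, $\ \Av_\nu\norm{\Gamma_{\mu\nu}}_2\lesssim\lambda$ and $\norm U_2\lesssim\lambda$.
\end{lemma}
\begin{proof}
We use Proposition \ref{contractions} with $m=2k$. In \eqref{gamma}, the term $j=k$ is $k\mathbf 1_{\mu=\nu}$, and the others are $\lesssim\lambda$ by part (ii). This gives the first bound, and the second follows since $D\geq\lambda^{-1}$.

The kernel $\nabla f_\mu$ has norm $\sqrt k$ and lies in $\mathscr L_k(H\oplus H')$, so it is connected. Expand $U$ by \eqref{product}. The terms with $j=k$ vanish, and those with $0<j<k$ are $\lesssim\lambda$ by part (ii). For $j=0$, the vector $\Av_\mu f_\mu\boxtimes\nabla f_\mu$ and its flip have norm $(k/D)^{1/2}\lesssim\lambda$, and part (i) applies.
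\end{proof}

\begin{proposition}\label{gap}
Let $\zeta$ be a subtracial vector of a coarse $M$-$M$-bimodule, and let $\varepsilon=\Av_\mu\norm{X_\mu\zeta-\zeta X_\mu}$. Then $\norm\zeta^2\lesssim\lambda^{1/2}+\varepsilon^{1/4}$.
\end{proposition}
\begin{proof}
For $V\in\K$, let $\Lambda(V)G=\delta(VG)$. By Proposition \ref{divergence}, this defines a bounded operator on $L^2(M)$. Its adjoint is given on polynomials by $\Lambda(V)^*G=E(V^*\nabla G)$. Put $\Lambda_\mu=\Lambda(V_\mu)$ and let $M$ act by left multiplication. Then \eqref{ibp} and the Leibniz rule give
\begin{equation}\label{relations}
\Lambda_\mu+\Lambda_\mu^*=kX_\mu,\qquad[\Lambda_\mu^*,X_\mu]=\Gamma_{\mu\mu}+\Lambda([X_\mu,V_\mu])^* .
\end{equation}
Proposition \ref{divergence} also yields the operator inequalities
\begin{equation}\label{matrix}
(\Lambda_\mu^*\Lambda_\nu)_{\mu,\nu}\leq k^2\lambda^{-1}(\Gamma_{\mu\nu})_{\mu,\nu},\qquad\Lambda(U)^*\Lambda(U)\leq4k^2\lambda^{-1}E(U^*U).
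\end{equation}
We may assume that $\zeta$ lies in a multiple of $L^2(M)\boxtimes L^2(M)$. Let all these operators act on the first leg. They commute with the right action of $M$, and \eqref{relations} and \eqref{matrix} remain valid.

Set $\eta_\mu=X_\mu\zeta-\zeta X_\mu$, so that $\norm{\eta_\mu}\leq2$. Since the right action commutes with $\Lambda_\mu$,
\[
\ip{[\Lambda_\mu^*,X_\mu]\zeta,\zeta}=\ip{\eta_\mu,\Lambda_\mu\zeta}-\ip{\Lambda_\mu^*\zeta,\eta_\mu}=k\ip{\eta_\mu,X_\mu\zeta}-2\operatorname{Re}\ip{\Lambda_\mu\eta_\mu,\zeta}.
\]
Averaging over $\mu$ and using \eqref{relations}, we get
\begin{equation}\label{stein}
k\norm\zeta^2\leq\Av_\mu\norm{\Gamma_{\mu\mu}-k}_2+\norm{\Lambda(U)\zeta}+k\varepsilon+2\norm{\Av_\mu\Lambda_\mu\eta_\mu}.
\end{equation}
By Lemma \ref{malliavin} and \eqref{matrix}, the first term is $\lesssim\lambda$ and the second is at most $2k\lambda^{-1/2}\norm U_2\lesssim\lambda^{1/2}$.

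It remains to bound the last term. Proposition \ref{contractions}(iii), with $m=4k$, shows that $\norm{\Gamma_{\mu\nu}X_\nu}_2\lesssim\norm{\Gamma_{\mu\nu}}_2$ and that products of at most four of the $X_\mu$ have $L^2$ norm $\lesssim1$. By \eqref{four}, $\norm{\eta_\mu X_\nu^2}\lesssim1$, whence $\norm{\eta_\mu X_\nu}^2\lesssim\norm{\eta_\mu}$. Therefore
\[
|\ip{\Gamma_{\mu\nu}\eta_\nu,\eta_\mu}|\leq\norm{\Gamma_{\mu\nu}X_\nu\zeta}\norm{\eta_\mu}+\norm{\Gamma_{\mu\nu}\zeta}\norm{\eta_\mu X_\nu}\lesssim\norm{\Gamma_{\mu\nu}}_2\norm{\eta_\mu}^{1/2}.
\]
With \eqref{matrix} and Lemma \ref{malliavin}, this gives
\[
\norm{\Av_\mu\Lambda_\mu\eta_\mu}^2\lesssim\lambda^{-1}\Av_\mu\Big(\norm{\eta_\mu}^{1/2}\Av_\nu\norm{\Gamma_{\mu\nu}}_2\Big)\lesssim\varepsilon^{1/2}.
\]
As $\varepsilon\leq2$, the claim follows from \eqref{stein}.
\end{proof}

Averaging removes the powers of $k$. Put $s=\lambda^{1/100}$, $L=\lceil s^{-4}\rceil$ and $u_\mu=e^{isX_\mu}$. Let $\U\subset M$ be the finite set of products of at most $L$ unitaries $u_\mu^{\pm1}$.

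\begin{corollary}\label{uniform}
Fix $p\geq1$, and let $o(1)$ denote quantities that depend only on $p$ and $q$ and tend to zero as $q\to1$.
\begin{enumerate}[(i)]
\item Every subtracial vector $\zeta$ of a coarse bimodule satisfies
\[
\norm\zeta\leq\max_{u\in\U}\norm{u\zeta-\zeta u}+o(1).
\]
\item If $\A\supset M$ satisfies Definition \ref{defmall}(iv), then every contraction $z\in\A$ satisfies
\[
\norm{z-E_M(z)}_2\leq\max_{u\in\U}\norm{uz-zu}_2+o(1).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\zeta$ be a subtracial vector of any bimodule. The operator $\Psi=\frac14\Av_\mu(2+\Ad u_\mu+\Ad u_\mu^*)$ satisfies $0\leq\Psi\leq1$. The vector $y=\Psi^L\zeta$ is a convex combination of the $u\zeta u^*$, $u\in\U$. It is thus subtracial, and $\norm{y-\zeta}\leq\max_{u\in\U}\norm{u\zeta-\zeta u}$. Moreover,
\[
\tfrac14\Av_\mu\norm{u_\mu y-yu_\mu}^2=\ip{(1-\Psi)\Psi^{2L}\zeta,\zeta}\leq1/L\leq s^4 .
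\]
Since $\norm{u_\mu-1-isX_\mu}_2\leq s^2\Vert X_\mu^2\Vert_2\lesssim s^2$, we obtain $\Av_\mu\norm{X_\mu y-yX_\mu}\lesssim s$. Part (i) now follows from Proposition \ref{gap}.

For (ii), we may double $p$ and so assume it even. Apply the above to $\zeta=z$, so that $y\in\A$ is a contraction. Let $\xi$ be the real or the imaginary part of $\frac12(y-E_M(y))$. It is a self-adjoint contraction with $\Av_\mu\norm{[X_\mu,\xi]}_2\lesssim s$. The $p$-fold tensor $\Xi=\xi\otimes_M\dots\otimes_M\xi$ is a subtracial vector of a coarse bimodule, and $\norm{X_\mu\Xi-\Xi X_\mu}\leq p\norm{[X_\mu,\xi]}_2$ by telescoping. By Proposition \ref{gap}, $\norm\Xi=o(1)$. The map $\phi(a)=E_M(\xi a\xi)$ is self-adjoint on $L^2(M)$, so Jensen's inequality gives
\[
\norm\Xi^2=\ip{\phi^p(1),1}\geq\ip{\phi(1),1}^p=\norm\xi_2^{2p}.
\]
Hence $\norm{y-E_M(y)}_2=o(1)$, which proves (ii).
\end{proof}

\subsection{Two flows acting ergodically}
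For $j=1,2$ and $t\in\R$, consider the unitaries $g_j(t)=\exp(it\lambda^{-1/2}x(e_j))$. Put $\ell_j=\ell(e_j)$, $r_j=r(e_j)$ and $B_j=\ell_j-r_j$. On $L^2(M)$,
\[
\Ad g_j(t)=e^{itZ_j},\qquad Z_j=\lambda^{-1/2}(B_j+B_j^*).
\]
We will use the following operators, which preserve each $\F_n$:
\[
Q=\sum_{j=1}^2B_jB_j^*,\qquad\widetilde Q=\sum_{j=1}^2B_j^*B_j,\qquad R=\sum_{j=1}^2(\ell_j\ell_j^*+r_jr_j^*).
\]

\begin{lemma}\label{Qbounds}
On $\F_n$, one has $0\leq R\leq2[n]$ and
\[
\widetilde Q-Q=\lambda(4[n]-R),\qquad Q\leq\lambda n(n+3),\qquad Q\leq\lambda n(2n-R+Q/2).
\]
\end{lemma}
\begin{proof}
The bound on $R$ is \eqref{row}. By \eqref{ccr}, on $\F_n$,
\begin{equation}\label{BB}
B_i^*B_j=2\lambda[n]\mathbf 1_{i=j}+B_jB_i^*-\lambda(\ell_j\ell_i^*+r_jr_i^*),
\end{equation}
which gives the identity. Let $h_1,h_2\in\F_n$ with $\sum\norm{h_j}^2=1$. Then
\[
\sum_{i,j}\ip{B_jB_i^*h_j,h_i}\leq\sum_{i,j}\norm{B_i^*h_j}^2\leq\norm{Q|_{\F_n}}.
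\]
Also $0\leq\Vert\sum\ell_jh_j\Vert^2=1+q\sum_{i,j}\ip{\ell_j\ell_i^*h_j,h_i}$, and likewise for $r$. Computing $\Vert\sum B_jh_j\Vert^2$ with \eqref{BB}, we find
\[
\norm{Q|_{\F_{n+1}}}\leq\norm{Q|_{\F_n}}+2\lambda n+2\lambda/q .
\]
Since $q\geq1/2$ and $Q\Omega=0$, the first bound on $Q$ follows.

For the second, let $n\geq1$ and define $J_\pm\colon\F_{n-1}\oplus\F_{n-1}\to\K_n$ by $J_\pm(h_1,h_2)=\sum_j(e_j'\otimes h_j\pm h_j\otimes e_j')$. By \eqref{ccr}, $J_\pm^*J_\pm=2(1\pm q^{n-1})$ and $J_+^*J_-=0$. Hence
\[
\frac{J_-J_-^*}{2\lambda n}+\frac{J_+J_+^*}4\leq1 .
\]
Multiplying by $\delta$ on the left and by $\nabla$ on the right gives $Q/(2\lambda n)+(2R-Q)/4\leq n$, which is the claim.
\end{proof}

In particular, by Lemma \ref{Qbounds} and \eqref{row},
\begin{equation}\label{Bnorm}
\norm{B_j|_{\F_n}}\leq\min\{\lambda^{1/2}(n+3),\,2\lambda^{-1/2}\}.
\end{equation}

\begin{proposition}\label{ergodic}\hfill
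\begin{enumerate}[(i)]
\item For $a$ in the domain of $N^{1/2}$, one has $\Vert(N+3)^{1/2}e^{itZ_j}a\Vert_2\leq e^{|t|}\Vert(N+3)^{1/2}a\Vert_2$.
\item There are operators $A_1,A_2$ on $L^2(M)$ with $\norm{A_j}\leq C$ and $\norm{[Z_j,A_j]}\leq C$, such that
\[
\sum_{j=1}^2\ip{[Z_j,A_j]a,a}\geq\tfrac1{47}\norm{a-\varphi(a)}_2^2,\qquad a\in L^2(M).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The operators $Z_j$ and $[N,Z_j]=\lambda^{-1/2}(B_j-B_j^*)$ are bounded, so $e^{itZ_j}$ preserves the domain of $N$. If $a$ lies in this domain and has homogeneous components $a_n$, then \eqref{Bnorm} gives
\[
|\ip{[N,Z_j]a,a}|\leq2\sum_n(n+3)\norm{a_n}\norm{a_{n+1}}\leq2\ip{(N+3)a,a}.
\]
Gronwall's lemma and a density argument complete the proof.

(ii) Let $n_0=\lfloor1/(10\lambda)\rfloor-1$. For $n\geq-2$, put $w(n)=1/(45+\min\{n,n_0\})$ and $v(n)=w(n)-w(n+1)$. Then $0\leq v(n)\leq(n+45)^{-2}$, and $v(n)=0$ for $n\geq n_0$. Define
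\[
A_j=\lambda^{-1/2}\big(B_jw(N)-w(N)B_j^*\big).
\]
A direct computation gives
\[
\lambda[Z_j,A_j]=B_j^2v(N)+v(N)B_j^{*2}+2w(N)[B_j^*,B_j]-2v(N-1)B_jB_j^* .
\]
By \eqref{BB} and \eqref{row}, $0\leq[B_j^*,B_j]\leq2\lambda[N]$. Together with \eqref{Bnorm}, this yields both norm bounds. The Cauchy--Schwarz inequality gives
\[
B_j^2v(N)+v(N)B_j^{*2}\geq-v(N)B_j^*B_j-v(N-2)B_jB_j^*.
\]
Since $2w(n)-v(n)\geq2w(n+1)$ and $\widetilde Q\geq Q$, the operator $\lambda\sum_j[Z_j,A_j]$ is bounded below by the degree-preserving operator that acts on $\F_n$ as
\[
T_n=2\lambda w(n+1)(4[n]-R)-\big(v(n)+2v(n-1)+v(n-2)\big)Q .
\]
As $T_0=0$, it suffices to show that $T_n\geq\lambda/47$ for $n\geq1$.

Let $1\leq n\leq n_0+1$. Then $\lambda n\leq1/10$ and $[n]\geq0.95\,n$. The average of the two bounds on $Q$ in Lemma \ref{Qbounds} gives $Q\leq\lambda n(Y+2)$, where $Y=1.6\,n-R/2\geq0$. The term subtracted in $T_n$ is thus at most
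\[
\frac{4\lambda n(Y+2)}{(n+43)^2}\leq\frac{4\lambda}{n+46}\cdot\frac{n(Y+2)}{n+40}\leq\frac{\lambda(4Y+0.2\,n)}{n+46}.
\]
The terms in $R$ cancel, and
\[
T_n\geq\frac{\lambda(8[n]-6.6\,n)}{n+46}\geq\frac{\lambda n}{n+46}\geq\frac\lambda{47}.
\]
For $n\geq n_0+2$, the subtracted term vanishes and $T_n\geq4\lambda[n_0+1]/(n_0+45)\geq\lambda/47$.
\end{proof}

\subsection{The obstruction to malleability}

\begin{theorem}\label{main}
For every integer $p\geq1$ there is $q_p\in(0,1)$ such that $M_q(d)$ is not $p$-malleable whenever $q_p<q<1$ and $2\leq d<\infty$.
\end{theorem}
\begin{proof}
Let $M=M_q(d)\subset\A$ satisfy Definition \ref{defmall}(iv). All automorphisms below preserve the trace. For an automorphism $\gamma$ of $\A$, set
\[
\rho(\gamma)=\inf_{w\in\A\text{ unitary}}\ \max_{u\in\U}\norm{w\gamma(u)w^*-u}_2 .
\]
This depends only on the class of $\gamma$ modulo inner automorphisms. We claim that if $q$ is close enough to $1$, in terms of $p$ only, then for all automorphisms $\beta,\gamma$ with $\beta|_M=\mathrm{id}$,
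\begin{equation}\label{doubling}
\rho(\gamma)<\tfrac1{10}\quad\Longrightarrow\quad\rho(\beta\gamma^{-1}\beta^{-1}\gamma)<\tfrac1{10}.
\end{equation}
The theorem follows from this claim. Indeed, suppose that $M$ is $p$-malleable. As $\U$ is finite, $\rho(\gamma_j)<1/10$ for large $j$, and \eqref{doubling} gives $\rho(\gamma_0)<1/10$. So there is a unitary $w$ with $\norm{uw-w\gamma_0(u)}_2<1/10$ for all $u\in\U$. This $w$ is a subtracial unit vector of the coarse bimodule in Definition \ref{defmall}(iii), which contradicts Corollary \ref{uniform}(i) for $q$ close to $1$.

Suppose that \eqref{doubling} fails for a sequence $(M_n,\A_n,\beta^{(n)},\gamma^{(n)})$ whose parameters $\lambda_n$ tend to $0$. After changing $\gamma^{(n)}$ by an inner automorphism, we have $\Vert\gamma^{(n)}(u)-u\Vert_2<1/10$ for all $u\in\U_n$. Fix a free ultrafilter $\omega$ and form the tracial ultraproducts $\mathbf M\subset\mathbf A$. Let $\beta$ and $\gamma$ be the induced automorphisms of $\mathbf A$, and put $\sigma=\beta\gamma^{-1}\beta^{-1}\gamma$. Let $\mathbf U\subset\mathbf M$ be the set of all $(u_n)_n$ with $u_n\in\U_n$. It suffices to find a unitary $w\in\mathbf A$ such that
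\begin{equation}\label{goal}
w\sigma(u)w^*=u,\qquad u\in\mathbf U.
\end{equation}
Indeed, lift $w$ to unitaries $w_n$ and choose $u_n$ realizing the maximum in the definition of $\rho$. Then \eqref{goal} shows that the quantity on the right of \eqref{doubling} tends to $0$ along $\omega$, a contradiction. By a similar choice of maximizers, Corollary \ref{uniform}(ii) gives
\begin{equation}\label{ultragap}
\norm{z-E_{\mathbf M}(z)}_2\leq\sup_{u\in\mathbf U}\norm{uz-zu}_2,\qquad z\in\mathbf A .
\end{equation}

\emph{Step 1: an algebra whose center contains $\mathbf U$.} Consider the elements of $\mathbf M$ that have a bounded representative $(a_n)$ with $\Vert N^{1/2}a_n\Vert_2=O(\lambda_n^{-1/25})$. By \eqref{lip}, they form a unital $*$-algebra. Let $\mathbf B$ be its weak closure. By \eqref{lip} and Duhamel's formula, $\Vert N^{1/2}u\Vert_2\leq Ls\sqrt k=O(\lambda^{-1/25})$ for $u\in\U$. Thus $\mathbf U\subset\mathbf B$.

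Let $(a_n)$ be a representative as above, and drop the index $n$. Put $m=\lfloor\lambda^{-1/10}\rfloor$, and let $G$ be the sum of the components of $a$ of order at most $m-k$. Then
\[
\norm{a-G}_2\leq(m-k)^{-1/2}\Vert N^{1/2}a\Vert_2=O(\lambda^{1/100}).
\]
For $u\in\U$, Duhamel's formula and Proposition \ref{contractions}(iii) give
\[
\norm{[u,G]}_2\leq Ls\max_\mu\norm{[X_\mu,G]}_2=O(\lambda^{-3/100+1/2-2/5}).
\]
Both bounds tend to zero, so $\mathbf U$ commutes with $\mathbf B$.

\emph{Step 2: a normalizing group.} Let $\mathbf G$ be the group generated by the unitaries $(g_j(t_n))_n$ with $j\in\{1,2\}$ and $|t_n|\leq1$. It normalizes $\mathbf B$ by Proposition \ref{ergodic}(i).

Let $a=(a_n)\in\mathbf M$ commute with $\mathbf G$, with $\norm{a_n}\leq1$. Then $\sup_{|t|\leq1}\Vert e^{itZ_j}a_n-a_n\Vert_2\to0$ along $\omega$. Averaging over $t$ shows that the integral of $1-\sin(y)/y$ against the spectral measure of $Z_j$ at $a_n$ tends to $0$. Hence, for each $\eta>0$, the vectors $b_n=\mathbf 1_{[-\eta,\eta]}(Z_j)a_n$ satisfy $\norm{a_n-b_n}_2\to0$. Now $|\ip{[Z_j,A_j]b_n,b_n}|\leq2\eta\norm{A_j}$, and both $A_j$ and $[Z_j,A_j]$ are uniformly bounded. As $\eta$ is arbitrary, $\ip{[Z_j,A_j]a_n,a_n}\to0$ for $j=1,2$. By Proposition \ref{ergodic}(ii), $a$ is a scalar. Combined with \eqref{ultragap}, this shows that
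\begin{equation}\label{trivial}
(\mathbf B\cup\mathbf G)'\cap\mathbf A=\C .
\end{equation}

\emph{Step 3: a non-zero intertwiner.} Let $b\in\mathbf B$ be unitary. For $u\in\mathbf U$, the element $\gamma(b)$ commutes with $\gamma(u)$, so $\norm{[u,\gamma(b)]}_2\leq1/5$. By \eqref{ultragap}, $\gamma(b)$ is within $1/5$ of $\mathbf M$, and therefore $\norm{\beta^{-1}\gamma(b)-\gamma(b)}_2\leq2/5$. Applying $\beta\gamma^{-1}$, we get $\norm{\sigma(b)-b}_2\leq2/5$.

Let $v\in\mathbf A$ be the unique element of minimal $L^2$ norm in the closed convex hull of the $b\sigma(b)^*$, for $b\in\mathbf B$ unitary. Then $\norm{v-1}_2\leq2/5$, so $v\neq0$. By uniqueness, $bv=v\sigma(b)$ for all $b\in\mathbf B$.

\emph{Step 4: a unitary intertwiner.} Let $\mathbf R$ be the relative commutant of $\{\operatorname{diag}(b,\sigma(b)):b\in\mathbf B\}$ in the $2\times2$ matrices over $\mathbf A$. It is a finite von Neumann algebra containing $e_{11}$, $e_{22}$ and $ve_{12}$. The unitaries $\operatorname{diag}(g,\sigma(g))$, $g\in\mathbf G$, normalize $\mathbf R$ and commute with $e_{11}$. They thus commute with the center-valued trace $z$ of $e_{11}$ in $\mathbf R$.

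Being central, $z$ is diagonal. By \eqref{trivial} and its image under $\sigma$, its two entries are scalars. They are equal because $z$ commutes with $ve_{12}\neq0$. Hence $z=1/2$, so $e_{11}$ and $e_{22}$ are equivalent in $\mathbf R$. A partial isometry implementing this equivalence has the form $we_{12}$, where $w\in\mathbf A$ is a unitary with $bw=w\sigma(b)$ for all $b\in\mathbf B$. This proves \eqref{goal}.
\end{proof}

\section{Application to the isomorphism problem}\label{application}

Two $\mathrm{II}_1$ factors are stably isomorphic if one is isomorphic to an amplification of the other. The interpolated free group factors are $L(\mathbb F_\infty)$ and the amplifications of $L(\mathbb F_2)=M_0(2)$; see \cite{Dyk94,Rad94}. The next statement is essentially contained in \cite{Shl04,Avs11}. We include a proof in the form we need.

\begin{proposition}\label{examples}
Let $-1<q<1$, $2\leq d<\infty$ and $q^{2p}d<1$. Then every amplification of $M_q(d)$ is $p$-malleable. Every interpolated free group factor is $1$-malleable.
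\end{proposition}
\begin{proof}
For $M=M_q(H)$ with $H=\R^d$, take $\A=\widetilde M$ and $\gamma_j=\alpha_{2^{-j-1}\pi}$, and let $\beta$ change the sign of the primed letters. Since $\beta\alpha_{-\theta}\beta^{-1}=\alpha_\theta$, conditions (i) and (ii) of Definition \ref{defmall} hold.

Suppose that a vector $\zeta$ satisfies $\ip{a\zeta b,\zeta}=\varphi(\phi(a)b)$, where $\phi$ is Hilbert--Schmidt on $L^2(M)$. This coefficient extends to a normal positive functional on $M\,\overline\otimes\,M^{\mathrm{op}}$, so $\zeta$ generates a coarse bimodule. It therefore suffices to find a total set of such vectors for (iii) and for (iv).

Let $\xi=I(f)$, where $f$ is an elementary tensor of $l$ letters, each in $H$ or in $H'$. For (iii), the map is $\phi(a)=E\gamma_0^{-1}(\xi^*a\xi)$. It vanishes on $\F_n(H)$ for $n>2l$, because every term of $\xi^*a\xi$ then has an unprimed letter. So it has finite rank.

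For (iv), assume that $f$ has a primed letter, and let $\phi_\xi(a)=E(\xi^*a\xi)$. By the Wick formula, $\phi_\xi$ is a finite linear combination of operators $E\,\ell(f_1)\ell(f_2)^*r(f_3)r(f_4)^*$ on $\F(H)$, where $f_3$ and $f_4$ share out the letters of $f$. Such a term vanishes if $f_4$ has a primed letter. Otherwise $f_3$ has one, and $E\,\ell(f_1)r(f_3)=0$. We may then replace $\ell(f_2)^*r(f_3)$ by the commutator of its two factors. By \eqref{ccr}, this commutator is a finite sum of products of creation and annihilation operators with a factor $q^N$. Thus $\phi_\xi$ changes the degree by a bounded amount, and $\norm{\phi_\xi|_{\F_n}}=O(|q|^n)$ as $n\to\infty$.

The map attached to $\xi_1\otimes_M\dots\otimes_M\xi_p$ is $\phi_{\xi_p}\cdots\phi_{\xi_1}$. It is Hilbert--Schmidt because $\sum_nd^nq^{2pn}<\infty$. These vectors are total, so (iv) holds.

The four conditions pass to matrices over $M\subset\A$. Let $P$ be a non-zero projection in such a matrix algebra over $M$. As $\A$ is a factor \cite{Ric05}, there are unitaries $w_j$ with $w_j\gamma_j(P)w_j^*=P$ and $\norm{w_j-1}_2\to0$. The restrictions of $\beta$ and $\Ad w_j\circ\gamma_j$ to the corner defined by $P$ satisfy (i) and (ii). The new bimodules in (iii) and (iv) are isomorphic to the corners of the old ones, so they are coarse. This proves the first statement.

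The case $q=0$, $d=2$, $p=1$ covers the amplifications of $L(\mathbb F_2)$. For $L(\mathbb F_\infty)=M_0(\ell^2)$ we use the same rotations. Then $\A$ is the free product of $M$ and $\gamma_0(M)$, and (iii) and (iv) follow from the decomposition of $L^2(\A)$ into reduced words.
\end{proof}

\begin{theorem}\label{isothm}
Let $d\geq2$ be an integer, and let $q_p$ be as in Theorem \ref{main}.
\begin{enumerate}[(i)]
\item If $q_1<q<1$, then $M_q(d)$ is not an interpolated free group factor. Neither is its free product with any tracial von Neumann algebra.
\item Let $-1<t<1$, $2\leq n<\infty$ and $t^{2p}n<1$. If $q_p<q<1$, then $M_q(d)$ is not stably isomorphic to $M_t(n)$.
\item There is a sequence $t_1<t_2<\cdots$ in $(0,1)$ such that no two of the factors $M_{t_i}(d)$ are stably isomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (ii) and the first sentence of (i) follow from Theorem \ref{main} and Proposition \ref{examples}. Let $M=M_q(d)$, and suppose that $M*P$ is an interpolated free group factor. Since $L^2(M*P)\ominus L^2(M)$ is coarse over $M$, the data that make $M*P$ $1$-malleable do the same for $M$. This is impossible for $q>q_1$.

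For (iii), suppose that $t_1<\dots<t_i$ have been chosen. Take $p$ with $t_i^{2p}d<1$, choose $t_{i+1}\in(\max\{t_i,q_p\},1)$, and apply (ii).
\end{proof}

\begin{remark}\hfill
\begin{enumerate}[1.]
\item For $d\geq2$, the $C^*$-algebra generated by $d$ $q$-Gaussian variables has a unique trace \cite{AJW26}, so an isomorphism between two such algebras extends to the factors. Hence, for $q>q_1$, this $C^*$-algebra is not isomorphic to that of a semicircular family, and each $d\geq2$ gives infinitely many isomorphism classes of $C^*$-algebras.
\item The thresholds $q_p$ come from a compactness argument, and we have not made them explicit. We do not determine the set of $q$ for which \eqref{GS} holds, and we make no claim about $q$ close to $-1$.
\end{enumerate}
\end{remark}

\end{document}
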